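\documentclass[oneside,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}
\allowdisplaybreaks

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\KK{\mathcal{K}}
\def\CC{\mathcal{C}}
\def\Arm{\mathcal{A}}
\def\Sp{\mathscr{S}}
\def\Pv{\mathscr{P}}
\def\one{\mathbf{1}}
\def\gap{\operatorname{gap}}
\def\dist{\operatorname{dist}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Singularity of the spectral sample and stability of pivotal points]{Singularity of the spectral sample in the scaling limit and stability of pivotal points}
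\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the crossing of a square in critical site percolation on the triangular lattice, the scaling limits of the Fourier spectral sample and of the pivotal set are shown to be mutually singular. This settles the scaling-limit form of a problem of Garban, Pete and Schramm; the lattice form was solved recently by Shmalo, using a pattern that is invisible in the limit. The two sets are told apart by their gaps. Almost surely there are arbitrarily small $\rho$ such that some point of the spectral sample has no other point of it at a distance between $\rho^2$ and $\rho$, and almost surely the pivotal set lacks this property. More precisely, the critical exponent for such gaps is $5/2$ for the first set and at most $20/11$ for the second, so that the two are not even bi-Lipschitz equivalent. The proof reads spectral mass as the stability of pivotal points under resampling of the configuration off a domain.
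\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and aim}
Two random sets govern the response of a critical percolation crossing to noise. The pivotal set $\Pv$ consists of the sites whose flip changes the outcome. The spectral sample $\Sp$ is drawn according to the squared Fourier--Walsh coefficients of the crossing. They have the same one- and two-point functions, and the description of $\Sp$ by Garban, Pete and Schramm \cite{GPS} is guided throughout by the analogy between them. Nevertheless, these authors expected the two sets to be quite different, and in \cite[Section~11]{GPS} they ask for a proof of mutual singularity. The problem has two forms: (a) the laws on the lattice are asymptotically singular; (b) their scaling limits are singular.

Item~(a) was established for the triangular lattice by Shmalo \cite{Shmalo}. He shows that a large spectral sample contains the three vertices of some elementary triangle, which a pivotal set never does. As he points out, this is a result about the discrete laws. A triangle shrinks to a point in the limit, so it leaves open even whether the two scaling limits differ.

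We prove Item~(b), which is the stronger statement. The limit of $\Sp$ has a meaning of its own: it is a spectral set, in the sense of Tsirelson \cite{Tsirelson}, of the black noise of percolation constructed by Schramm and Smirnov \cite{SchrammSmirnov}, see \cite[Section~10]{GPS}. Our use of resampling echoes the work of Vidmar and Warren \cite{VW} on another nonclassical noise, the noise of splitting, in which the local maxima of a Brownian motion play the part that pivotal points play here.

\subsection{The setting in outline}
Here are the notions needed to state the results. Formal definitions follow in Section~\ref{sec:prelim}.

\subsubsection{The two sets}
Colour the sites of the triangular lattice of mesh $\eta$ open or closed, independently and with equal probability. Let $f=\pm1$ according as the unit square $Q$ is or is not crossed from left to right by an open path. The pivotal set $\Pv_\eta$ is a function of the configuration $\omega$. The spectral sample $\Sp_\eta$ is specified only through its law, $\PP(\Sp_\eta=S)=\hat f(S)^2$. Both are random compact subsets of $Q$. We write $\Pv$ and $\Sp$ for any of their subsequential limits in law as $\eta\downarrow0$, in the Hausdorff metric.

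\subsubsection{Resampling off a domain}\label{par:resampling}
For a set of sites $A$, let $\omega_A$ agree with $\omega$ on $A$ and with an independent copy of $\omega$ elsewhere. Then
\begin{equation}\label{eq:intro}
\PP(x\in\Sp_\eta\subset A)=\PP(x\text{ is pivotal in both }\omega\text{ and }\omega_A),\qquad x\in A.
\end{equation}
Identities of this kind are used in \cite{GPS}. The counterpart for the noise of splitting is \cite[Proposition~4.2]{VW}, which equates spectral mass inside a domain with the probability that a Brownian maximum survives resampling off it. In \cite[Theorem~4.9]{VW} survival with positive probability, tested against every event of a suitable class, is then upgraded to an almost sure statement. Our argument has a similar outline.

\subsubsection{Gaps}
Say that a compact set $s$ has an \emph{$(r,\rho)$-gap} if there is an $x\in s$ such that no $y\in s$ satisfies $r<|x-y|<\rho$. Its \emph{gap exponent} is
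\begin{equation}\label{eq:gap}
\gap(s):=\sup\{\gamma\geq1: s\text{ has a }(\rho^\gamma,\rho)\text{-gap for arbitrarily small }\rho>0\},
\end{equation}
with $\gap(\emptyset):=1$.

\subsection{Summary and discussion of results}
Our findings are the following.
\begin{enumerate}[(I)]
\item\label{I} \emph{Almost surely $\gap(\Sp)=5/2$.}
\item\label{II} \emph{Almost surely $\gap(\Pv)\leq 20/11$.}
\item\label{III} \emph{The laws of $\Sp$ and $\Pv$ are mutually singular. Under any coupling there is almost surely no bi-Lipschitz bijection between the two sets. The laws on the lattice remain asymptotically singular after any perturbation of the sets by $o(1)$ in the Hausdorff metric.}
\end{enumerate}
The formal statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:singular}.

The exponents have a simple origin. For an annulus around a pivotal point to contain no pivotal point, it must be crossed by six arms, which carries the exponent $35/12$. For an annulus around a point of $\Sp_\eta$ to be free of $\Sp_\eta$, by \eqref{eq:intro} it is enough that the point stay pivotal when the annulus is resampled. This asks for four arms in each of two independent configurations and carries only the exponent $2\cdot 5/4$. The discrepancy was noticed in \cite[Remark~4.6]{GPS}, in connection with the probability that the whole set is small. It gives \ref{II} and the upper bound in \ref{I} by first moments (Proposition~\ref{prop:upper}).

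The substance of the paper is the lower bound in \ref{I}. A second moment produces gaps in $\Sp$ with positive probability, but singularity requires probability one, and the spectral sample has no evident independence from which to get a zero-one law. The conditional estimates of \cite[Section~5]{GPS} allow one to condition $\Sp_\eta$ on avoiding a set. We need to condition it also on hitting sets.

To do so we write the spectral projection of $f$ onto an arbitrary macroscopic event as a signed combination of resamplings off domains. The combination involves cancellations that we cannot evaluate. But near a given point all the relevant resamplings leave the configuration intact, and so all the terms share a single nonnegative local factor (Proposition~\ref{prop:factor}). The cancellations are confined to a second factor, which does not see the annulus. The outcome is a lower bound whose constant does not depend on the event (Proposition~\ref{prop:lower}), and this uniformity replaces the zero-one law (Proposition~\ref{prop:as}).

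We use the values of the arm exponents, which is why we work on the triangular lattice. We do not prove that the bound $20/11$ is attained.

\subsection{Plan of the article}
Section~\ref{sec:prelim} fixes notation and lists the facts that we quote. Section~\ref{sec:stability} treats the stability of pivotal points. The gaps, and with them the singularity, are dealt with in Section~\ref{sec:gaps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation and conventions}
Sites are viewed both as points of the plane and as faces of the dual hexagonal lattice. The square $Q=[0,1]^2$ is discretized in the usual way, so that exactly one of an open left-right crossing and a closed top-bottom crossing is present. The configuration $\omega$ has values $\pm1$, with $+1$ for open. For a set of sites $A$, $\FF_A$ is the $\sigma$-field generated by $\omega|_A$. The norm $\|\cdot\|$ is that of $\mathrm L^2(\PP)$.

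A set of sites $B$ is \emph{pivotal} if $f$ is not determined by the colours off $B$; thus $\Pv_\eta=\{x:\{x\}\text{ is pivotal}\}$. For a site $x$ and $0\leq r\leq R$ we put
\[
\Lambda_x(r):=\{\text{sites }y:|y-x|\leq r\},\qquad W_x(r,R):=\Lambda_x(R)\setminus\Lambda_x(r),
\]
and we let $Q_\delta:=\{z\in Q:\dist(z,\partial Q)\geq2\delta\}$.

The compact subsets of $Q$ form a compact metric space $(\KK,d_H)$ for the Hausdorff distance, with $\emptyset$ as an isolated point. Let $G(r,\rho)\subset\KK$ be the family of sets that have an $(r,\rho)$-gap. It is closed, because the inequalities in the definition of a gap are strict. If $s\in G(\rho^\gamma,\rho)$, $2^{-n}\leq\rho<2^{-n+1}$ and $\gamma'<\gamma$, then $s\in G(2^{-n\gamma'},2^{-n})$ provided $n$ is large. Hence in \eqref{eq:gap} we may restrict to $\rho=2^{-n}$ and rational $\gamma$, and $\gap$ is a Borel function on $\KK$.

The letters $c,C$ stand for positive finite constants that may change from line to line. They are absolute unless they carry a subscript naming a parameter. The mesh is always sent to zero first: ``for small $\eta$'' means for $\eta$ below a threshold that may depend on all the numerical parameters.

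\subsection{Spectrum and resampling}
Write $\chi_S:=\prod_{x\in S}\omega(x)$ and $f=\sum_S\hat f(S)\chi_S$. For a function $g$ of the configuration let $\nabla_xg$ be half of the difference between its values with $x$ open and with $x$ closed. Then
\[
\nabla_x\chi_S=\one_{\{x\in S\}}\chi_{S\setminus\{x\}},\qquad \EE[\chi_S\mid\FF_A]=\one_{\{S\subset A\}}\chi_S,\qquad \nabla_xf=\one_{\{x\in\Pv_\eta\}}.
\]
For a family $\CC$ of sets put $f^\CC:=\sum_{S\in\CC}\hat f(S)\chi_S$. Let $W$ be a set of sites, let $x\neq y$ lie off $W$, and let $B$ be disjoint from $W$. Parseval's identity gives
\begin{align}
\PP(x\in\Sp_\eta,\ \Sp_\eta\cap W=\emptyset,\ \Sp_\eta\in\CC)&=\big\|\EE[\nabla_xf^\CC\mid\FF_{W^c}]\big\|^2,\label{eq:one}\\
\PP(\{x,y\}\subset\Sp_\eta,\ \Sp_\eta\cap W=\emptyset)&=\big\|\EE[\nabla_x\nabla_yf\mid\FF_{W^c}]\big\|^2,\label{eq:two}\\
\PP(\Sp_\eta\cap B\neq\emptyset,\ \Sp_\eta\cap W=\emptyset)&=\big\|\EE\big[f-\EE[f\mid\FF_{B^c}]\,\big|\,\FF_{W^c}\big]\big\|^2.\label{eq:box}
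\end{align}
Upper bounds on these will come from the following consequence of independence:
\begin{equation}\label{eq:square}
|g|\leq\one_{U}\one_{V},\quad U\in\FF_W,\quad V\in\FF_{W^c}\quad\Longrightarrow\quad\big\|\EE[g\mid\FF_{W^c}]\big\|^2\leq\PP(U)^2\,\PP(V).
\end{equation}
Finally, let $\omega'$ be an independent copy of $\omega$, and let $\omega_A$ equal $\omega$ on $A$ and $\omega'$ off $A$. Then
\begin{equation}\label{eq:resample}
\nabla_x\EE[f\mid\FF_A]=\one_{\{x\in A\}}\,\PP(x\in\Pv_\eta(\omega_A)\mid\omega).
\end{equation}

\subsection{Some properties of critical percolation}\label{sub:perc}
We collect here everything that we take from the literature.

Let $\Arm_x(r,R)$ be the event that $W_x(r,R)$ is crossed from the inside to the outside by four disjoint paths of alternating colours. By convention it is the sure event if $R<2r$ or $R<10\eta$. Put
\[
\alpha(r,R):=\PP(\Arm_x(r,R)),\qquad\alpha(R):=\alpha(0,R),\qquad m_\eta:=\eta^{-2}\alpha(1).
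\]
Let $\beta(r,R)$ be the probability that $W_x(r,R)$ is crossed by six disjoint monochromatic paths, not all of the same colour. For $x\in Q_\delta$, $r\leq R\leq\delta$ and small $\eta$,
\begin{equation}\label{eq:pivarms}
\text{if some subset of }\Lambda_x(r)\text{ is pivotal, then }\Arm_x(r,R)\text{ occurs.}
\end{equation}

\begin{enumerate}[(1),wide,labelwidth=!,labelindent=0pt]
\item\label{p:quasi} \emph{Quasi-multiplicativity} (\cite{Kesten}, \cite[Section~4]{Nolin}). For $0\leq r\leq u\leq R$,
\[
c\,\alpha(r,u)\alpha(u,R)\leq\alpha(r,R)\leq C\,\alpha(r,u)\alpha(u,R).
\]
Changing a radius by a bounded factor changes $\alpha$ by a bounded factor.

\item\label{p:exp} \emph{Exponents} (\cite{SmirnovWerner}, \cite[Section~5]{Nolin}). For $\varepsilon>0$ and $\eta\leq r\leq R$,
\[
c_\varepsilon(r/R)^{5/4+\varepsilon}\leq\alpha(r,R)\leq C_\varepsilon(r/R)^{5/4-\varepsilon},\qquad\beta(r,R)\leq C_\varepsilon(r/R)^{35/12-\varepsilon}.
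\]
In particular $\alpha(d)\leq C(R/(d\vee\eta))^{3/2}\alpha(R)$ for $d\vee\eta\leq R$, whence
\begin{equation}\label{eq:sum}
\sum_{y\in\Lambda_x(R)}\alpha(|x-y|)\leq C(R/\eta)^2\alpha(R),\qquad R\geq\eta.
\end{equation}

\item\label{p:tail} \emph{Size of the spectral sample.} We have
\[
\lim_{\lambda\downarrow0}\limsup_{\eta\downarrow0}\PP(|\Sp_\eta|\leq\lambda m_\eta)=0.
\]
On $\{\Sp_\eta\neq\emptyset\}$ this is contained in the main theorem of \cite{GPS}. Besides, $\PP(\Sp_\eta=\emptyset)=(\EE f)^2\to0$, because the crossing probability of a square tends to $1/2$ \cite{Smirnov}.

\item\label{p:boundary} \emph{The boundary.} Almost surely $\Sp$ and $\Pv$ are disjoint from $\partial Q$; cf.\ \cite[Section~7]{GPS}. Indeed, $\Sp_\eta$ and $\Pv_\eta$ each meet a box with probability at most that of the box being pivotal. A pivotal box of side $\delta$ on $\partial Q$, at distance about $j\delta$ from the nearest corner, has three arms in a half-plane up to distance of order $j\delta$, and two arms from there up to distance of order one. The half-plane exponents being $2$ and $1$ \cite{SmirnovWerner}, the sum over the boxes is at most $C_\varepsilon\sum_{j\leq1/\delta}j^{-2+\varepsilon}(j\delta)^{1-\varepsilon}$, which tends to $0$ with $\delta$.

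\item\label{p:faces} \emph{Faces and separation.} Let $0<2u\leq v$. Reveal the colours off $\Lambda_x(v)$. From every change of colour along the ring of hexagons surrounding $\Lambda_x(v)$, follow the interface into $\Lambda_x(v)$ until it reaches $\Lambda_x(u)$ or returns to the ring, revealing the hexagons on its two sides. We call this the \emph{exploration of $W_x(u,v)$}. It reveals nothing in $\Lambda_x(u)$, and given its outcome the unrevealed colours are independent and uniform.

An even number of interfaces reach $\Lambda_x(u)$. If there are exactly four, then the component $\Delta\supset\Lambda_x(u)$ of the unrevealed hexagons is surrounded by four connected monochromatic arcs of alternating colours, the \emph{faces}, which meet at the endpoints of these interfaces. Let $h$ be the indicator of an open path in $\Delta$ that joins the two open faces. The exploration is called \emph{$q$-good} if exactly four interfaces reach $\Lambda_x(u)$ and their endpoints are at mutual distances at least $qu$.

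We need the two standard estimates of Kesten's separation of arms; see \cite{Kesten}, \cite[Section~4]{Nolin} and, in the language of interfaces and faces, \cite[Appendix~A]{SchrammSteif} and \cite[Section~3 and Appendix]{GPS2}. In both, $u$ and $v$ are arbitrary and $\eta$ is small.
\begin{enumerate}[(a),leftmargin=3em]
\item For each $\varepsilon>0$ there is a $q>0$, not depending on $u$ and $v$, such that with probability at least $1-\varepsilon$ the endpoints of all the interfaces that reach $\Lambda_x(u)$ are at mutual distances at least $qu$.
\item For each $q>0$ there is a $c_q>0$ such that, given any $q$-good outcome of the exploration, $x$ is pivotal for $h$ with probability at least $c_q\alpha(u)$.
\end{enumerate}
(For (b), four well-separated arms from $x$ to distance $u/2$ are extended to the faces through four disjoint corridors of width of order $qu$, by the RSW and FKG inequalities.)
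\end{enumerate}

\section{Stability of the pivotal points}\label{sec:stability}

We begin by showing that a point with four long arms is very likely to be surrounded by good faces at some scale, with a quality $q$ that is fixed once and for all.

By \ref{p:quasi} there is an absolute constant $C^*$ such that
\begin{equation}\label{eq:Cstar}
\alpha(u/2)\,\alpha(u,v)\leq C^*\alpha(v),\qquad 0<2u\leq v.
\end{equation}
If six interfaces cross an annulus, then so do six disjoint paths of alternating colours. Therefore, choosing first $K\geq2$ large by \ref{p:exp}, and then $q$ small by \ref{p:faces}(a), we can arrange that for every $u>0$ and small $\eta$,
\begin{equation}\label{eq:bad}
\PP\left(\begin{array}{c}\text{in the exploration of }W_x(u,Ku)\text{ at least four interfaces}\\ \text{reach }\Lambda_x(u),\text{ but the exploration is not }q\text{-good}\end{array}\right)\leq\frac{\alpha(u,Ku)}{2C^*}.
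\end{equation}
We fix these absolute constants $K$ and $q$.

\begin{definition}\label{def:J}
Given a site $x$, $\delta>0$ and $\ell\in\mathbb N$, put $v_i:=\delta(2K)^{1-i}$ and $u_i:=v_i/K$, so that $v_{i+1}=u_i/2$. Let $J$ be the least $i\leq\ell$ for which the exploration of $W_x(u_i,v_i)$ is $q$-good, with $J:=\infty$ if there is none. On $\{J<\infty\}$ let $\Delta$ and $h$ be those of the $J$-th exploration, and let $I$ be the indicator that $x$ is pivotal for $h$. On $\{J=\infty\}$ put $\Delta:=\Lambda_x(u_\ell)$ and $I:=0$. Let $\HH$ be the $\sigma$-field generated by $J$, $\Delta$ and the restriction of $\omega$ to the complement of $\Delta$.
\end{definition}

The explorations can be run one after the other, from the outside in, and none of those up to the $J$-th looks at $\Delta$. Thus, given $\HH$, the colours in $\Delta$ are independent and uniform. Moreover $\HH\subset\FF_{\Lambda_x(u_\ell)^c}$, and by \ref{p:faces}(b)
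\begin{equation}\label{eq:X}
\EE[I\mid\HH]\geq c\,\alpha(u_J)\quad\text{on }\{J<\infty\}.
\end{equation}

\begin{lemma}\label{lem:J}
For small $\eta$, $\PP(\Arm_x(0,2\delta),\ J=\infty)\leq2^{-\ell}\alpha(\delta)$.
\end{lemma}
\begin{proof}
On $\Arm_x(0,2\delta)$ at least four interfaces reach $\Lambda_x(u_i)$ in each of the explorations. So the event in question entails $\Arm_x(0,v_{\ell+1})$ and, for each $i\leq\ell$, the event of \eqref{eq:bad} with $u=u_i$. The latter depends only on the colours in $W_x(u_i,v_i+\eta)$. These $\ell+1$ events are therefore independent, and the probability is at most
\[
\alpha(v_{\ell+1})\prod_{i=1}^\ell\frac{\alpha(u_i,v_i)}{2C^*}.
\]
Now apply \eqref{eq:Cstar} for $i=\ell,\ell-1,\ldots,1$.
\end{proof}

Next we specify the events on which the spectral sample is to be conditioned.

\begin{definition}
Partition $Q$ into $4^k$ squares of side $2^{-k}$, the \emph{cells}, assigning their boundaries in any fixed way. A family $\CC\subset\KK$ is of \emph{level $k$} if whether $s\in\CC$ depends only on which cells $s$ meets. A site is \emph{$\delta$-deep} if it is at distance at least $4\delta$ from the boundary of its cell.
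\end{definition}

For such a family, $\nabla_xf^\CC$ is a signed function with no monotonicity. Its dependence on the colours near $x$ is nonetheless the same as that of $\nabla_xf$.

\begin{proposition}\label{prop:factor}
Let $\CC$ be of level $k$, let $x$ be $\delta$-deep and put $L_k:=3^{4^k}$. For small $\eta$, in the notation of Definition~\ref{def:J}, we have the following assertions.
\begin{enumerate}[(i)]
\item\label{f:i} $|\nabla_xf^\CC|\leq L_k\one_{\Arm_x(0,2\delta)}$.
\item\label{f:ii} There is an $\HH$-measurable $D$ such that $\nabla_xf^\CC=D\,I$ on $\{J<\infty\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a collection $T$ of cells, the indicator that $S$ meets exactly the cells of $T$ is $\sum_{T'\subset T}(-1)^{|T\setminus T'|}\one_{\{S\subset\bigcup T'\}}$. Hence $\one_\CC(S)=\sum_Aa_A\one_{\{S\subset A\}}$, where $A$ runs over the unions of cells and $\sum_A|a_A|\leq L_k$. Consequently $f^\CC=\sum_Aa_A\EE[f\mid\FF_A]$, and by \eqref{eq:resample}
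\begin{equation}\label{eq:signed}
\nabla_xf^\CC=\sum_{A\ni x}a_A\,\PP(x\in\Pv_\eta(\omega_A)\mid\omega).
\end{equation}
Every $A$ in this sum contains the cell of $x$. So $\omega_A=\omega$ on $\Lambda_x(2\delta)$, and \ref{f:i} follows from \eqref{eq:pivarms}.

For the same reason $\omega$ and all these $\omega_A$ have the same $J$, the same $\Delta$, the same faces and the same colours in $\Delta$. Suppose $J<\infty$. An open left-right crossing can enter and leave $\Delta$ only through the two open faces, and an excursion in $\Delta$ from a face to itself can be replaced by a path in that face. Thus, with the colours off $\Delta$ held fixed, $f(\omega_A)$ is a nondecreasing function of $h$ alone. Let $b_A\in\{0,1\}$ be the indicator that this function is not constant. Then
\[
\one_{\{x\in\Pv_\eta(\omega_A)\}}=b_A\,I\quad\text{on }\{J<\infty\}.
\]
Setting $b_A:=0$ on $\{J=\infty\}$, we see that $b_A$ is $\HH\vee\sigma(\omega')$-measurable. As $\omega'$ is independent of $\omega$, $\EE[b_A\mid\omega]$ is $\HH$-measurable. By \eqref{eq:signed} we may take $D:=\sum_{A\ni x}a_A\EE[b_A\mid\omega]$.
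\end{proof}

We count the points of the spectral sample that exhibit a gap:
\begin{equation}\label{eq:N}
N=N(\delta_0,r,\rho):=\#\{x\in\Sp_\eta\cap Q_{\delta_0}:\Sp_\eta\cap W_x(r,\rho)=\emptyset\}.
\end{equation}
On any event of finite level, such points make up on average a proportion at least of order $\alpha(r,\rho)$ of the spectral sample. What matters is that the constant does not depend on the level.

\begin{proposition}\label{prop:lower}
There is an absolute constant $c^*>0$ with the following property. For all $k\in\mathbb N$, $\delta_0>0$ and $\varepsilon>0$ there is a $\rho_0>0$ such that, whenever $0<r<\rho\leq\rho_0$, for small $\eta$ and every family $\CC$ of level $k$,
\[
\EE[N;\Sp_\eta\in\CC]\geq c^*\alpha(r,\rho)\Big(\EE\big[|\Sp_\eta\cap Q_{\delta_0}|;\Sp_\eta\in\CC\big]-\varepsilon m_\eta\Big).
\]
\end{proposition}
\begin{proof}
The parameters $\delta$ and $\ell$ of Definition~\ref{def:J} will be chosen at the end, and we take $\rho_0:=v_{\ell+1}$. Let $x$ be $\delta$-deep. Write $W:=W_x(r,\rho)$ and
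\[
Z:=\EE[I\mid\FF_{W^c}].
\]
Note that $\HH\subset\FF_{W^c}$. The quantity $\EE[Z^2\mid\HH]$ is the conditional probability that $x$ is pivotal for $h$ both before and after $W$ is resampled. We first bound it from below.

If $I=1$, then four alternating arms join $x$ to the faces, and so the event
\[
V:=\{J<\infty\}\cap\Arm_x(0,r)\cap\Arm_x(\rho,u_J)
\]
occurs. Since $V\in\FF_{W^c}$, we get $Z=Z\one_V$. On $\{J<\infty\}$ we have $\PP(V\mid\HH)=\alpha(r)\alpha(\rho,u_J)$. By the conditional Cauchy--Schwarz inequality, \eqref{eq:X} and \ref{p:quasi}, on this event
\begin{equation}\label{eq:stable}
\EE[Z^2\mid\HH]\geq\frac{\EE[I\mid\HH]^2}{\alpha(r)\alpha(\rho,u_J)}\geq\frac{c\,\alpha(u_J)}{\alpha(r)\alpha(\rho,u_J)}\,\EE[I\mid\HH]\geq c^*\alpha(r,\rho)\,\EE[I\mid\HH],
\end{equation}
with $c^*$ absolute.

By Proposition~\ref{prop:factor}\ref{f:ii}, $\EE[\nabla_xf^\CC\mid\FF_{W^c}]=DZ$ on $\{J<\infty\}$. Using \eqref{eq:one}, then \eqref{eq:stable} and $I=I^2$, we obtain
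\begin{align*}
\PP(x\in\Sp_\eta,\ \Sp_\eta\cap W=\emptyset,\ \Sp_\eta\in\CC)&\geq\EE[D^2Z^2;J<\infty]\\
&\geq c^*\alpha(r,\rho)\,\EE[D^2I^2;J<\infty]\\
&=c^*\alpha(r,\rho)\Big(\|\nabla_xf^\CC\|^2-\EE[(\nabla_xf^\CC)^2;J=\infty]\Big)\\
&\geq c^*\alpha(r,\rho)\Big(\PP(x\in\Sp_\eta,\ \Sp_\eta\in\CC)-L_k^2\,2^{-\ell}\alpha(\delta)\Big).
\end{align*}
In the last line we used \eqref{eq:one} with $W=\emptyset$, Proposition~\ref{prop:factor}\ref{f:i} and Lemma~\ref{lem:J}.

Now sum over the $\delta$-deep sites of $Q_{\delta_0}$. For small $\eta$ at most $C2^k\delta\eta^{-2}$ sites of $Q_{\delta_0}$ are not $\delta$-deep, and for each of them $\PP(x\in\Sp_\eta)=\PP(x\in\Pv_\eta)\leq\alpha(\delta_0)\leq C_{\delta_0}\alpha(1)$. Also $\alpha(\delta)\leq C_\delta\alpha(1)$. The claimed inequality therefore holds with
\[
C_{\delta_0}2^k\delta+C_\delta L_k^2\,2^{-\ell}
\]
in place of $\varepsilon$. It remains to choose $\delta$ small and then $\ell$ large.
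\end{proof}

\section{Gaps and singularity}\label{sec:gaps}

\subsection{Gaps that do not occur}
For the pivotal set the cost of a gap comes from a deterministic fact.

\begin{lemma}\label{lem:six}
Let $z\in Q_\delta$ be a site, let $3r<R\leq\delta$ and let $\eta$ be small. If $\Pv_\eta$ meets $\Lambda_z(2r)$ but not $W:=W_z(3r,R)$, then $W$ is crossed by six disjoint monochromatic paths, not all of the same colour.
\end{lemma}
\begin{proof}
Let $x\in\Pv_\eta\cap\Lambda_z(2r)$. Exchanging the colours and the two directions if necessary, suppose that there is an open left-right crossing. Then $x$ is open and all such crossings pass through it. Two disjoint closed paths lead from neighbours of $x$ to the top and to the bottom, and both cross $W$.

Let $O_1$ and $O_2$ be the sets of open sites joined to the left side and to the right side, respectively, by open paths that avoid $x$. They are disjoint, since $x$ is pivotal. Every open left-right crossing contains a crossing of $W$ inside $O_1$. If $O_1$ did not contain two disjoint crossings of $W$, then by Menger's theorem a single site of $W$ would lie on all the crossings of $W$ inside $O_1$. That site would be pivotal, contrary to assumption. The same applies to $O_2$, so we have four disjoint open crossings of $W$ as well.
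\end{proof}

\begin{proposition}\label{prop:upper}
Almost surely $\gap(\Pv)\leq20/11$ and $\gap(\Sp)\leq5/2$.
\end{proposition}
\begin{proof}
Fix $\delta>0$ and $\gamma>1$. Let $\rho$ be small and put $r:=\rho^\gamma$. Choose at most $Cr^{-2}$ points $w\in Q_{2\delta}$ so that the open discs of radius $r$ about them cover $Q_{2\delta}$. If $s\subset Q_{2\delta}$ and $s\in G(r,\rho)$, then for one of these $w$ the set $s$ belongs to
\[
\mathcal O_w:=\big\{s\in\KK: s\text{ meets }\{y:|y-w|<r\}\text{ and misses }\{y:2r\leq|y-w|\leq\rho/2\}\big\},
\]
which is open in $\KK$. Let $z$ be a site nearest to $w$. For small $\eta$ we have $z\in Q_\delta$, and a set of sites belonging to $\mathcal O_w$ meets $B:=\Lambda_z(2r)$ and misses $W:=W_z(3r,\rho/3)$.

By Lemma~\ref{lem:six}, \eqref{eq:pivarms} and independence,
\[
\PP(\Pv_\eta\in\mathcal O_w)\leq\beta(3r,\rho/3)\,\alpha(\rho,\delta).
\]
The function $f-\EE[f\mid\FF_{B^c}]$ is bounded by $2$ and vanishes unless $B$ is pivotal. So \eqref{eq:box}, \eqref{eq:square} and \eqref{eq:pivarms} give
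\[
\PP(\Sp_\eta\in\mathcal O_w)\leq4\,\alpha(3r,\rho/3)^2\,\alpha(\rho,\delta).
\]
Insert \ref{p:exp}, pass to the limit by the portmanteau theorem, and sum over $w$. Since
\[
-2\gamma+\tfrac{35}{12}(\gamma-1)+\tfrac54=\tfrac{11\gamma-20}{12},\qquad-2\gamma+\tfrac52(\gamma-1)+\tfrac54=\tfrac{2\gamma-5}{4},
\]
we find that, as $\rho\downarrow0$,
\begin{align*}
\PP\big(\Pv\subset Q_{2\delta},\ \Pv\in G(\rho^\gamma,\rho)\big)&\leq\rho^{(11\gamma-20)/12+o(1)},\\
\PP\big(\Sp\subset Q_{2\delta},\ \Sp\in G(\rho^\gamma,\rho)\big)&\leq\rho^{(2\gamma-5)/4+o(1)}.
\end{align*}
These bounds are summable along $\rho=2^{-n}$ when $\gamma>20/11$ and $\gamma>5/2$, respectively. We conclude by Borel--Cantelli, letting $\delta\downarrow0$ with the help of \ref{p:boundary}.
\end{proof}

\subsection{Gaps that do occur}
Proposition~\ref{prop:lower} has to be matched by a second moment. This is where the restriction $\gamma<5/2$ enters.

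\begin{lemma}\label{lem:second}
Let $1<\gamma<5/2$ and $0<\delta_0<1/4$. For all sufficiently small $\rho$, with $r:=\rho^\gamma$, and for small $\eta$, the count \eqref{eq:N} satisfies
\[
\EE[N^2]\leq C_{\delta_0}\,\alpha(r,\rho)^2m_\eta^2.
\]
\end{lemma}
\begin{proof}
For sites $x,y\in Q_{\delta_0}$ let $p(x,y)$ be the probability that both are counted in $N$, and put $d:=|x-y|$. Then $p(x,y)=0$ unless $d\leq r$ or $d>\rho$. If $x\neq y$ and $\nabla_x\nabla_yf\neq0$, then $x$ is pivotal for some colour of $y$, and vice versa. By \eqref{eq:pivarms}, there are then four alternating arms in every annulus of outer radius at most $\delta_0$ that is centred at one of the two sites and does not contain the other. Also $|\nabla_x\nabla_yf|\leq1$.

Suppose $0<d\leq r$. Apply \eqref{eq:two} and \eqref{eq:square} with $W:=W_x(2r,\rho)$, $U:=\Arm_x(2r,\rho)$ and
\[
V:=\Arm_x(0,d/3)\cap\Arm_y(0,d/3)\cap\Arm_x(2d,2r)\cap\Arm_x(\rho,\delta_0).
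\]
The four events making up $V$ are independent. By \ref{p:quasi},
\[
p(x,y)\leq\alpha(2r,\rho)^2\alpha(d/3)^2\alpha(2d,2r)\alpha(\rho,\delta_0)\leq C_{\delta_0}\,\alpha(r,\rho)\alpha(1)\alpha(d).
\]
The same final bound holds for $d=0$, with \eqref{eq:one} in place of \eqref{eq:two}. By \eqref{eq:sum} the pairs with $d\leq r$ contribute at most
\[
C_{\delta_0}\,\alpha(r,\rho)\,m_\eta\,(r/\eta)^2\alpha(r)\leq C_{\delta_0}\,\alpha(r,\rho)^2m_\eta^2\cdot\frac{r^2}{\alpha(r,1)\alpha(r,\rho)}.
\]
By \ref{p:exp} the last fraction is $\rho^{(5-2\gamma)/4+o(1)}$, uniformly in $\eta\leq r$. It is thus at most $1$ for small $\rho$.

Suppose now $d>\rho$, and put $d':=d\wedge\delta_0$. This time take
\[
W:=W_x(r,\rho/3)\cup W_y(r,\rho/3),\qquad U:=\Arm_x(r,\rho/3)\cap\Arm_y(r,\rho/3),
\]
\[
V:=\Arm_x(2d,\delta_0)\cap\bigcap_{z\in\{x,y\}}\big(\Arm_z(0,r)\cap\Arm_z(\rho/3,d'/3)\big).
\]
Again all the events involved depend on disjoint sets of sites, and we get
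\[
p(x,y)\leq\alpha(r,\rho/3)^4\,\alpha(2d,\delta_0)\,\alpha(r)^2\alpha(\rho/3,d'/3)^2\leq C_{\delta_0}\,\alpha(r,\rho)^2\alpha(1)\alpha(d).
\]
By \eqref{eq:sum} with $R=\sqrt2$ these pairs contribute at most $C_{\delta_0}\alpha(r,\rho)^2m_\eta^2$.
\end{proof}

We can now pass from positive probability to probability one.

\begin{proposition}\label{prop:as}
Let $1<\gamma<5/2$ and let $(\rho_n)$ be any sequence of positive numbers tending to $0$. Almost surely $\Sp\in G(\rho_n^\gamma,\rho_n)$ for infinitely many $n$.
\end{proposition}
\begin{proof}
Passing to a subsequence of meshes, we may assume that $(\Sp_\eta,\,1\wedge(|\Sp_\eta|/m_\eta))$ converges in law to a pair $(\Sp,M)$. By \ref{p:tail}, $M>0$ and $\Sp\neq\emptyset$ almost surely.

Write $G_n:=G(\rho_n^\gamma,\rho_n)$ and suppose that the assertion fails. By \ref{p:boundary} and inner regularity there are $n_0\in\mathbb N$, $\delta_0>0$ and a compact family $\mathcal V\subset\KK$ of non-empty subsets of $Q_{2\delta_0}$ such that
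\[
\PP(\Sp\in\mathcal V)>0\qquad\text{and}\qquad\mathcal V\cap G_n=\emptyset\quad\text{for all }n\geq n_0.
\]
Put $\theta:=\EE[M;\Sp\in\mathcal V]>0$.

Take any $k$ with $5\cdot2^{-k}\leq2\delta_0$. For $s\in\KK$ let $[s]$ be the closure of the union of the cells of side $2^{-k}$ that $s$ meets, so that $d_H(s,[s])\leq2\cdot2^{-k}$. The family $\CC_k:=\{s:d_H([s],\mathcal V)\leq3\cdot2^{-k}\}$ is of level $k$, and
\begin{equation}\label{eq:sandwich}
\{s:d_H(s,\mathcal V)<2^{-k}\}\subset\CC_k\subset\{s:d_H(s,\mathcal V)\leq5\cdot2^{-k}\}.
\end{equation}
In particular its members are contained in $Q_{\delta_0}$. The family on the left of \eqref{eq:sandwich} is open and contains $\mathcal V$, so by the portmanteau theorem
\[
\liminf_{\eta}\,m_\eta^{-1}\,\EE\big[|\Sp_\eta\cap Q_{\delta_0}|;\Sp_\eta\in\CC_k\big]\geq\theta.
\]

Choose $n\geq n_0$, depending on $k$, so large that Proposition~\ref{prop:lower} with $\varepsilon=\theta/4$ and Lemma~\ref{lem:second} both apply to $\rho=\rho_n$, $r=\rho_n^\gamma$. If $N>0$, then $\Sp_\eta\in G_n$. Hence, for small $\eta$ along our subsequence, the Cauchy--Schwarz inequality gives
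\[
\PP(\Sp_\eta\in G_n\cap\CC_k)\geq\frac{\EE[N;\Sp_\eta\in\CC_k]^2}{\EE[N^2]}\geq\frac{(c^*\theta/2)^2}{C_{\delta_0}}=:p.
\]
The number $p>0$ does not depend on $k$. Both $G_n$ and the family on the right of \eqref{eq:sandwich} are closed. Using the portmanteau theorem once more, and then $\mathcal V\cap G_n=\emptyset$, we arrive at
\[
p\leq\PP\big(\Sp\in G_n,\ d_H(\Sp,\mathcal V)\leq5\cdot2^{-k}\big)\leq\PP\big(0<d_H(\Sp,\mathcal V)\leq5\cdot2^{-k}\big).
\]
The right-hand side tends to $0$ as $k\to\infty$, a contradiction.
\end{proof}

\subsection{Singularity}
Propositions~\ref{prop:upper} and~\ref{prop:as} together prove

\begin{theorem}\label{thm:main}
Consider the left-right crossing of the unit square in critical site percolation on the triangular lattice. Let $\Sp$ and $\Pv$ be any subsequential scaling limits of its spectral sample and of its pivotal set. Then
\[
\gap(\Sp)=\frac52\quad\text{a.s.}\qquad\text{and}\qquad\gap(\Pv)\leq\frac{20}{11}\quad\text{a.s.}
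\]
\end{theorem}

\begin{corollary}\label{cor:singular}
We have the following assertions.
\begin{enumerate}[(i)]
\item\label{c:i} The laws of $\Sp$ and $\Pv$ are mutually singular.
\item\label{c:ii} Under any coupling of $\Sp$ and $\Pv$ there is almost surely no bi-Lipschitz bijection between them.
\item\label{c:iii} Let $\Sp_\eta'$ and $\Pv_\eta'$ be random elements of $\KK$ such that $d_H(\Sp_\eta',\Sp_\eta)$ and $d_H(\Pv_\eta',\Pv_\eta)$ tend to $0$ in probability. Then the total variation distance between the laws of $\Sp_\eta'$ and $\Pv_\eta'$ tends to $1$ as $\eta\downarrow0$.
\end{enumerate}
\end{corollary}
\begin{proof}
\ref{c:i}. The Borel set $\{\gap>2\}$ carries the law of $\Sp$ and is null for that of $\Pv$.

\ref{c:ii}. A bijection that is bi-Lipschitz with constant $L$ turns an $(r,\rho)$-gap into an $(Lr,\rho/L)$-gap. It therefore preserves the gap exponent.

\ref{c:iii}. Every sequence of meshes tending to $0$ has a subsequence along which $\Sp_\eta$ and $\Pv_\eta$ both converge in law, and then $\Sp_\eta'$ and $\Pv_\eta'$ have the same limits. The total variation distance is lower semicontinuous under weak convergence, and by \ref{c:i} it equals $1$ for the limits.
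\end{proof}

\begin{remark}
With $\Sp_\eta'=\Sp_\eta$ and $\Pv_\eta'=\Pv_\eta$, assertion~\ref{c:iii} is the singularity theorem of \cite{Shmalo}. In general it shows that the two sets can be told apart by an observer who sees them at any resolution tending to zero, however slowly.
\end{remark}

\end{document}
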